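\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}
\def\ud{\,{\rm d}}
\def\R{\mathbb{R}}
\allowdisplaybreaks

\begin{document}

\title{Explicit formulas for the Camassa-Holm type equations and the exact time of wave breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Luo, Ye and Yin \cite{lyy} recently characterized the $H^s$ data, $s>\frac52$, for which the solution of the Camassa-Holm equation breaks. They asked how the breaking time $T^*$ and the sharp H\"older exponent of the breaking profile can be read from the datum. We answer both questions. For every $u_0\in C^1_b(\R)$, with no decay or sign condition, we prove
$$T^*=\sup\big\{t>0:\ S_\xi\le K\coth(tK/2)\ \text{ for all }\xi\in\R\big\},$$
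where $K$ and $S_\xi$ are explicit self-adjoint integral operators depending linearly on $u_0$. More precisely, the Morse index of $K\coth(tK/2)-S_\xi$ is the number of times the particle $\xi$ has broken before time $t$. For smooth decaying data the H\"older exponent is $\frac{k+2}{2k+3}$, where $k$ is the highest order of vanishing of the initial momentum at the particles which break first. The proofs rest on an explicit formula for the solution, valid before and after breaking for all data which are uniformly locally in $H^1$. We also obtain explicit formulas and exact lifespans for the two-component Camassa-Holm system and the Novikov equation.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the lifespan of the solutions to three equations of Camassa-Holm type. We write ${\rm p}(x)=\frac12e^{-|x|}$ and call $m=u-u_{xx}$ the momentum.

The basic model is the Camassa-Holm (CH) equation \cite{ch}
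\begin{equation}\label{CH}
u_t+uu_x=-\partial_x{\rm p}\ast\Big(u^2+\frac12u_x^2\Big).
\end{equation}
It is integrable and has peaked solitons. Its solutions can break, which means that $u$ stays bounded while $u_x$ does not \cite{ce}. After breaking they continue as global conservative solutions \cite{bc,hr}.

Its integrable counterpart with a cubic nonlinearity is the Novikov equation \cite{n,hw}
\begin{equation}\label{N}
u_t+u^2u_x=-\partial_x{\rm p}\ast\Big(u^3+\frac32uu_x^2\Big)-\frac12{\rm p}\ast u_x^3.
\end{equation}

Coupling \eqref{CH} with a density gives the two-component Camassa-Holm system \cite{ci}
\begin{equation}\label{2CH}
u_t+uu_x=-\partial_x{\rm p}\ast\Big(u^2+\frac12u_x^2+\frac12\rho^2\Big),\qquad \rho_t+(u\rho)_x=0.
\end{equation}
It also has global conservative solutions, and breaking takes place only where the density vanishes \cite{ghr,g}. We treat \eqref{CH} as the case $\rho=0$ of \eqref{2CH}.

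The local theory is well understood. Extending the work of Danchin \cite{d}, Ye, Yin and Guo \cite{yyg} used Lagrangian coordinates to prove that all three equations are locally well-posed at the critical regularity $u_0\in B^{1+\frac1p}_{p,1}$, $1\le p<\infty$. The CH equation is ill-posed in the other critical Besov spaces \cite{glmy,gyy}. The next problem is to find out how long the local solutions live. Sufficient conditions for breaking, with upper bounds for the lifespan, are given in \cite{ce,b} and in many other papers. McKean \cite{mk2} showed that a CH solution with integrable momentum breaks exactly when some positive initial momentum lies to the left of some negative one. Luo, Ye and Yin \cite{lyy} extended this to all $u_0\in H^s$, $s>\frac52$, computed several breaking times numerically, and raised two questions.
\begin{itemize}
\item[(Q1)] What is the exact breaking time $T^*$, in terms of $u_0$?
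\item[(Q2)] What is the sharp H\"older exponent $\alpha(u_0)$ of $u(T^*)$, in terms of $u_0$?
\end{itemize}
Concerning (Q2), Kim, Kwon and Yoon \cite{kky} found the exponent $\frac35$ for a class of smooth data; see also \cite{lz} for generic singularities.

The obstacle in (Q1) is the nonlocal term. Along a characteristic the slope obeys a Riccati equation whose coefficient depends on the whole unknown solution, so that comparison arguments give only bounds for $T^*$. We write the Lagrangian equations as a Toda flow of bounded operators on $L^2(\R)$, in a form which survives breaking and needs no sign of the momentum. This flow is solved by a factorization. Breaking then turns out to be the passage of an eigenvalue through zero in a family of self-adjoint operators which is \emph{monotone in time}.

We separate these two steps into two abstract theorems. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and the norm of $L^2=L^2(\R;\mathbb C)$; the operator norm is also written $\|\cdot\|$. For $\xi\in\R$ let $\Pi=\Pi_\xi$ be the multiplication by $1_{(\xi,\infty)}$. If $E$ is positive and invertible, $(\Pi E\Pi)^{-1}$ denotes the inverse on $L^2(\xi,\infty)$.

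\begin{theo}\label{abs1}
Let $I\ni0$ be an interval. Let $\mathcal K(t)$ and $L(t)$, $t\in I$, be bounded operators on $L^2$, respectively $C^1$ and continuous in norm, such that
\begin{equation}\label{lax}
\mathcal K_t=L\mathcal K-\mathcal KL,\qquad L+L^*=\tfrac12(\mathcal K+\mathcal K^*),\qquad \Pi L\Pi=L\Pi.
\end{equation}
Put $K=\mathcal K(0)$ and $E(t)=e^{tK^*/2}e^{tK/2}$, and let $G_t=LG$, $G(0)={\rm Id}$. Then $\mathcal KG=GK$, $G^*G=E$, and the following hold.
\begin{itemize}
\item[\rm(1)] If $b\in C^1(I;L^2(\xi,\infty))$ solves $b_t=-\Pi L^*b$, and $f(t)=(\Pi E(t)\Pi)^{-1}b(0)$, then
$$b(t)=G(t)f(t),\qquad \|b(t)\|^2=\langle f(t),b(0)\rangle.$$
\item[\rm(2)] Suppose also that $L(t)$ has a kernel $L(t;x,s)$ which vanishes for $s>x$ and is bounded near $(\xi,\xi)$, locally uniformly in $t$. Then $f(t,x)-b(t,x)\to0$ as $x\downarrow\xi$, outside a null set.
\item[\rm(3)] If $a\in C^1(I;L^2(-\infty,\xi))$ solves $a_t=({\rm Id}-\Pi)La$, then $\|a(t)\|^2\le e^{|t|\|K\|}\|a(0)\|^2$.
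\end{itemize}
\end{theo}

In what follows the function $\lambda\coth(t\lambda/2)$ is given the value $2/t$ at $\lambda=0$.

\begin{theo}\label{abs2}
Let $K$ be bounded and self-adjoint on $L^2$, let $g\in L^2(\xi,\infty)$, and let $\ell$ be a bounded linear functional such that
$$S=K-2\Pi K+2\ell(\cdot)\,g$$
is self-adjoint. For $t>0$ define
$$\Phi(t)=\int_0^te^{\tau K}\ud\tau,\qquad \Delta(t)=1-\ell\Big(\Phi(t)(\Pi e^{tK}\Pi)^{-1}g\Big).$$
Then the negative spectrum of $K\coth(tK/2)-S$ consists of finitely many eigenvalues. Their number, with multiplicity, is the number of zeros of $\Delta$ in $(0,t)$.
\end{theo}

We now state the main results. The subscript ${\rm ul}$ marks uniformly local spaces. Strong solutions, their lifespan $T^*$, and conservative solutions are defined in Section 2; for data in the critical Besov spaces, $T^*$ is the lifespan of the solutions of \cite{yyg}. Given real data $(u_0,\rho_0)\in H^1_{\rm ul}\times L^2_{\rm ul}$, set
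$$v_0=u_0-u_0'-i\rho_0,\qquad e_\xi(x)=e^{-(x-\xi)/2}\,1_{x>\xi},$$
and define a bounded self-adjoint operator on $L^2$ by
\begin{equation}\label{K}
K\psi(x)=\frac12\int_{-\infty}^xe^{(s-x)/2}\,\overline{v_0(s)}\,\psi(s)\ud s+\frac{v_0(x)}2\int_x^\infty e^{(x-s)/2}\psi(s)\ud s.
\end{equation}
For the CH equation its kernel is simply $\frac12e^{-|x-s|/2}(u_0-u_0')(\min\{x,s\})$.

\begin{theo}\label{formula}
Let $(u_0,\rho_0)\in H^1_{\rm ul}\times L^2_{\rm ul}$ and $f_{t,\xi}=(\Pi_\xi e^{tK}\Pi_\xi)^{-1}e_\xi$. The conservative solution of \eqref{2CH} and its characteristics $y(t,\xi)$ are given, for all $t,\xi\in\R$, by
\begin{equation}\label{sol}
y(t,\xi)=\xi-\log\langle f_{t,\xi},e_\xi\rangle,\qquad
u\big(t,y(t,\xi)\big)=\frac{\langle Ke^{tK}f_{t,\xi},f_{t,\xi}\rangle}{\langle e^{tK}f_{t,\xi},f_{t,\xi}\rangle},
\end{equation}
and $\rho(t)\ud x$ is the image of $\rho_0\ud\xi$ under $y(t,\cdot)$. If $v_0$ is continuous near $\xi$, then
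\begin{equation}\label{z}
y_\xi=e^{y-\xi}|z|^2,\qquad\text{where}\quad z(t,\xi)=f_{t,\xi}(\xi+).
\end{equation}
\end{theo}

We say that the particle $\xi$ \emph{breaks} at time $t$ if $y_\xi(t,\xi)=0$. Put
\begin{equation}\label{S}
S_\xi=K-2\Pi_\xi K\Pi_\xi+v_0(\xi)\langle\,\cdot\,,e_\xi\rangle e_\xi.
\end{equation}
The next theorem answers (Q1).

\begin{theo}\label{time}
{\rm(1)} In the setting of Theorem \ref{formula}, let $v_0$ be continuous near $\xi$ and let $\rho_0(\xi)=0$. The number of times in $(0,t)$ at which the particle $\xi$ breaks equals the number of negative eigenvalues of $K\coth(tK/2)-S_\xi$. Its first breaking time is
$$T(\xi)=\sup\big\{t>0:\ S_\xi\le K\coth(tK/2)\big\}\in(0,\infty].$$
{\rm(2)} For every $u_0\in C^1_b(\R)$, the lifespan of the strong solution of the CH equation is
\begin{equation}\label{T}
T^*=\inf_\xi T(\xi)=\sup\big\{t>0:\ S_\xi\le K\coth(tK/2)\ \text{ for all }\xi\big\}.
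\end{equation}
{\rm(3)} Let $(u_0,\rho_0)\in C^1_b\times C_b$ be periodic or satisfy $\liminf_{|x|\to\infty}|\rho_0(x)|>0$. Then \eqref{T} holds for \eqref{2CH}, with $\xi$ running over the zeros of $\rho_0$ and $\inf\emptyset=\infty$.
\end{theo}

For (Q2), let $\alpha(u_0)=\sup\{\alpha\in(0,1]:u(T^*)\in C^{0,\alpha}_{\rm loc}\}$. The set $\Gamma=\{\xi:T(\xi)=T^*\}$ and the function $z_*=z(T^*,\cdot)$ are expressed through $u_0$ by the two preceding theorems. We write $X\asymp Y$ if $C^{-1}Y\le X\le CY$ for some constant $C>0$.

\begin{theo}\label{holder}
Consider the CH equation with $u_0\in C^1(\R)$, $u_0,u_0'\to0$ at infinity, and $T^*<\infty$. Then $\Gamma$ is compact and nonempty, and $z_*\ge0$.
\begin{itemize}
\item[\rm(1)] For $0<\alpha\le1$, we have $u(T^*)\in C^{0,\alpha}_{\rm loc}$ if and only if, for some $C$,
\begin{equation}\label{rh}
\int_Jz_*\le C\Big(\int_Jz_*^2\Big)^\alpha\quad\text{for all intervals $J$ with }|J|\le1.
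\end{equation}
\item[\rm(2)] Always $\alpha(u_0)\ge\frac12$. If $u_0\in C^2$, then $m_0=0$ on $\Gamma$ and $\alpha(u_0)\le\frac23$. If $u_0\in C^3$, then $\alpha(u_0)\le\frac35$.
\item[\rm(3)] If $u_0\in C^2$ and $|m_0(x)|\asymp|x-\xi|^{k(\xi)}$ near each $\xi\in\Gamma$, with $0<k(\xi)<\infty$, then
\begin{equation}\label{alpha}
\alpha(u_0)=\frac{k+2}{2k+3},\qquad k=\max_{\xi\in\Gamma}k(\xi).
\end{equation}
\item[\rm(4)] If $u_0\in C^\infty$, then \eqref{alpha} holds with no further assumption. Here $k(\xi)\in\{1,3,5,\dots\}\cup\{\infty\}$ is the order of vanishing of $m_0$ at $\xi$, and $k=\infty$ gives $\alpha(u_0)=\frac12$.
\end{itemize}
\end{theo}

For the Novikov equation the operator is no longer self-adjoint. With $v_0=u_0-u_0'$, let
\begin{equation}\label{M}
M\psi(x)=\int_{-\infty}^x\Big(2v_0(x)v_0(s)-e^{s-x}v_0(s)^2\Big)\psi(s)\ud s+v_0(x)^2\int_x^\infty e^{x-s}\psi(s)\ud s.
\end{equation}

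\begin{theo}\label{nov}
Let $u_0\in B^{1+\frac1p}_{p,1}\cap H^1$ with $1\le p<\infty$, and let $f_{t,\xi}=(\Pi_\xi e^{tM^*/2}e^{tM/2}\Pi_\xi)^{-1}e_\xi^2$. The solution of \eqref{N} has the lifespan
$$T^*=\inf\Big\{t>0:\ \inf_\xi f_{t,\xi}(\xi+)=0\Big\},$$
and for $0\le t<T^*$ it is given by
\begin{equation}\label{solN}
y(t,\xi)=\xi-\tfrac12\log\big(2\langle f_{t,\xi},e_\xi^2\rangle\big),\qquad
u\big(t,y(t,\xi)\big)=e^{y(t,\xi)-\xi}\,\langle e^{tM/2}f_{t,\xi},v_0\rangle.
\end{equation}
\end{theo}

\begin{rema}
For the CH equation the two operators have a simple meaning. Write $\psi=\frac12\phi-\phi'$ with $\phi$ real and compactly supported. If $m_0$ is a measure without an atom at $\xi$, integration by parts gives
$$\|\psi\|^2=\int\Big(\phi'^2+\frac14\phi^2\Big),\qquad \langle K\psi,\psi\rangle=\frac12\int m_0\phi^2,\qquad \langle S_\xi\psi,\psi\rangle=\frac12\int{\rm sign}(\xi-x)\,m_0\phi^2.$$
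Thus $S_\xi$ measures the positive momentum to the left of $\xi$ and the negative momentum to its right. Formula \eqref{T} is a Rayleigh-Ritz principle: each pair $(\xi,\psi)$ gives an upper bound for $T^*$, and $T^*$ is the infimum of these bounds. Since $\max\{2/t,|\lambda|\}\le\lambda\coth(t\lambda/2)\le|\lambda|+2/t$, the solution is global exactly when $S_\xi\le|K|$ for all $\xi$. Otherwise
$$\frac{2}{\sup_\xi\max\sigma(S_\xi)}\le T^*\le\frac{2}{\sup_\xi\max\sigma(S_\xi-|K|)}<\infty.$$
As a check, take $u_0=e^{-|x+q|}-e^{-|x-q|}$ with $q>0$, and $\xi=0$. Both operators act in the span of $e_{\pm q}$. There $K$ has the eigenvalues $\pm\lambda$ with $\lambda^2=1-e^{-2q}$, and $\max\sigma(S_0)=1+e^{-q}$. Theorem \ref{time} gives $\cosh(\lambda T(0))=e^q$, the known peakon-antipeakon collision time.
\end{rema}

\begin{rema}
The closest earlier result is due to McKean \cite{mk1,mk2}. For integrable momentum he expressed the CH flow by Fredholm determinants built from a discrete spectrum, and breaking by the vanishing of one of them. This already describes $T^*$ implicitly in that class. Other exact solutions concern multipeakons \cite{bss,hls} and decaying data \cite{e}. Theorems \ref{formula} and \ref{time} need neither determinants nor discrete spectrum, so they apply equally to slowly decaying, periodic, almost periodic and step-like data. To our knowledge the variational formula \eqref{T} and the index formula are new even for compactly supported smooth data.

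Theorem \ref{abs1} is a version of the $QR$ solution of the Toda flow, due to Symes \cite{s}; see \cite{dlt} for infinite dimensions. That method was applied to positive peakons in \cite{rb}, and by Li \cite{li} to rapidly decaying data with positive momentum. Square roots of the Jacobian, as in \eqref{lag} below, appear in \cite{le,lee,lyy}, and a Lagrangian Lax pair of differential type appears in \cite{eg}. In spirit, \eqref{sol} is close to G\'erard's formula for the Benjamin-Ono equation \cite{ge}.
\end{rema}

Section 2 sets up the Lagrangian system and the notions of solution. Theorems \ref{abs1} and \ref{abs2} are proved in Section 3. In Section 4 we apply them to the three equations.

\section{Preliminaries}

Let $\|f\|_{L^p_{\rm ul}}=\sup_x\|f\|_{L^p(x,x+1)}$. The spaces $H^1_{\rm ul}$ and $W^{1,1}_{\rm ul}$ are defined accordingly, and both embed in $C_b$.

\begin{lemm}\label{volterra}
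For $\kappa>0$, the kernel $g_1(x)e^{-\kappa(x-s)}g_2(s)1_{s<x}$ defines an operator on $L^2$ of norm at most $C_\kappa\|g_1\|_{L^2_{\rm ul}}\|g_2\|_{L^2_{\rm ul}}$.
\end{lemm}
\begin{proof}
On $(j,j+1)\times(k,k+1)$ the kernel has $L^2$ norm at most $Ce^{-\kappa|j-k|}\|g_1\|_{L^2_{\rm ul}}\|g_2\|_{L^2_{\rm ul}}$. Apply Young's inequality on $\mathbb Z$.
\end{proof}

For real $y,U$ and complex $Z,W$ we consider the system
\begin{equation}\label{lag}
\left\{\begin{array}{l}
y_t=U,\qquad U_t=-Q,\qquad Z_t=W,\qquad W_t=\frac12(U^2-P)Z,\\[3pt]
(y,U,Z,W)|_{t=0}=\big(\xi,\ u_0,\ 1,\ \frac12(u_0'+i\rho_0)\big),
\end{array}\right.
\end{equation}
where $P$ and $Q$ are defined by
\begin{equation}\label{PQ}
(P\pm Q)(\xi)=\int_{\pm(\eta-\xi)>0}e^{\pm(y(\xi)-y(\eta))}\big(U^2|Z|^2+2|W|^2\big)(\eta)\ud\eta.
\end{equation}

\begin{lemm}\label{local}
Let $(u_0,\rho_0)\in H^1_{\rm ul}\times L^2_{\rm ul}$ and $X=(W^{1,1}_{\rm ul})^2\times(L^2_{\rm ul})^2$. Then \eqref{lag} has a unique maximal solution $(y-\xi,U,Z,W)\in C^1(I;X)$, which exists as long as its norm stays bounded. Moreover,
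\begin{equation}\label{con}
y_\xi=|Z|^2,\qquad U_\xi+i\rho_0=2\overline ZW.
\end{equation}
\end{lemm}
\begin{proof}
When $y-\xi$ is bounded, the kernels in \eqref{PQ} are $O(e^{-|\xi-\eta|})$, and
$$P_\xi=Qy_\xi,\qquad Q_\xi=Py_\xi-U^2|Z|^2-2|W|^2.$$
Hence $P,Q:X\to W^{1,1}_{\rm ul}$ are Lipschitz on bounded sets, and Picard's theorem applies. The function $D=y_\xi-|Z|^2$ satisfies $D_{tt}=-PD$ and $D(0)=D_t(0)=0$, so $D=0$. This gives the first identity and, after differentiation in $t$, the real part of the second. Finally ${\rm Im}(\overline ZW)$ is constant in time.
\end{proof}

For each $\xi$ we take $Z(\cdot,\xi)$ to be the solution of $Z_{tt}=\frac12(U^2-P)Z$ with the data in \eqref{lag}. The coefficient is continuous and bounded in $\xi$. Therefore $Z$ and $W$ are continuous wherever $v_0$ is, and they are bounded if $v_0$ is.

By \eqref{con}, $y(t,\cdot)$ is nondecreasing and onto, and $U_\xi=\rho_0=0$ wherever $y_\xi=0$. So we may define $u(t,y(t,\xi))=U(t,\xi)$, and $\rho(t)\ud x$ as the image of $\rho_0\ud\xi$. We call $(u,\rho)$ the \emph{conservative solution}. The zeros of $Z(\cdot,\xi)$ are isolated, so for almost every $t$ we have $Z\ne0$ almost everywhere. At such times $(u_x+i\rho)\circ y=2W/Z$, and $P,Q$ are the values at $y$ of ${\rm p}\ast(u^2+\frac12u_x^2+\frac12\rho^2)$ and of its derivative. Differentiating $\int\varphi(y)Uy_\xi\ud\xi$ and $\int\varphi(y)\rho_0\ud\xi$ in $t$, for a test function $\varphi$, shows that \eqref{2CH} holds in distributions.

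A \emph{strong solution} on $[0,T]$ is a distributional solution with $u\in C^1([0,T]\times\R)$, $\rho\in C([0,T]\times\R)$, and $u,u_x,\rho$ bounded. The lifespan $T^*$ is the supremum of such $T$.

\begin{lemm}\label{ident}
{\rm(1)} Let $(u_0,\rho_0)\in C^1_b\times C_b$. A strong solution of \eqref{2CH} exists on $[0,T]$ if and only if $[0,T]\subset I$ and $\inf_{[0,T]\times\R}|Z|>0$. It then equals the conservative solution.

{\rm(2)} For data in $H^1\times L^2$, the conservative solution is the one constructed in \cite{hr,ghr}.
\end{lemm}
\begin{proof}
If $\inf|Z|>0$, then $y(t,\cdot)$ is a $C^1$ diffeomorphism and $2W/Z$ is bounded and continuous. So the conservative solution is strong.

Conversely, let $(u,\rho)$ be strong, let $y$ be the flow of $u$, and put $U=u\circ y$. Then $y_\xi=\exp\int_0^tu_x\circ y$ is bounded above and below, and $(\rho\circ y)y_\xi=\rho_0$. Put $h=(U_\xi^2+\rho_0^2)/y_\xi$. We have $y_t=U$ and $U_t=-Q$, where $P,Q$ are given by \eqref{PQ} with the density $U^2y_\xi+\frac12h$. Differentiating in $\xi$, and then using the definition of $h$, we get
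\begin{equation}\label{lin3}
(y_\xi)_t=U_\xi,\qquad (U_\xi)_t=\tfrac12h+(U^2-P)y_\xi,\qquad h_t=2(U^2-P)U_\xi.
\end{equation}
Define $(Z,W)$ by the two linear equations in \eqref{lag}. The triple $(|Z|^2,2{\rm Re}(\overline ZW),4|W|^2)$ solves the linear system \eqref{lin3} with the same data as $(y_\xi,U_\xi,h)$. The two triples coincide, so $(y,U,Z,W)$ is the solution of Lemma \ref{local}.

The solutions of \cite{hr,ghr} are defined by the same equations for $(y,U,h)$; see also \cite[Sections 1--2]{eg}. Their label is $\xi+\int_{-\infty}^\xi\mathcal E_0$, where $\mathcal E_0\in L^1$ is the initial energy density. After returning to the label $\xi$, the preceding argument proves (2).
\end{proof}

We finally compare with the Besov theory. Let $s=1+\frac1p$ and $1\le p<\infty$. By \cite[Theorems 1.3--1.5]{yyg}, each of the three equations has a unique solution with $u\in C([0,T];B^s_{p,1})$, and $\rho-1\in C([0,T];B^{s-1}_{p,1})$ in the case of \eqref{2CH}. The time $T$ is bounded below in terms of the norm of the data. These solutions are strong, because $B^{s-1}_{p,1}\hookrightarrow C_b$.

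\begin{lemm}\label{besov}
These solutions can be continued as long as $\|u\|_{W^{1,\infty}}+\|\rho\|_{L^\infty}$ stays bounded.
\end{lemm}
\begin{proof}
We use two standard estimates \cite{book}, \cite[Lemmas 2.1 and 2.4]{yyg}. For $\sigma>0$,
$$\|fg\|_{B^\sigma_{p,1}}\le C\big(\|f\|_{L^\infty}\|g\|_{B^\sigma_{p,1}}+\|g\|_{L^\infty}\|f\|_{B^\sigma_{p,1}}\big).$$
If $f_t+wf_x=g$, then
$$\|f(t)\|_{B^s_{p,1}}\le\|f(0)\|_{B^s_{p,1}}+C\int_0^t\Big(\|g\|_{B^s_{p,1}}+\|w_x\|_{L^\infty}\|f\|_{B^s_{p,1}}+\|f_x\|_{L^\infty}\|w\|_{B^s_{p,1}}\Big)\ud\tau.$$
Apply them to $u$. In the case of \eqref{2CH}, apply them also to $\theta=(1+\partial_x)^{-1}(\rho-1)$, which is bounded in $W^{1,\infty}$ and solves
$$\theta_t+u\theta_x=-u-u\theta+(1+\partial_x)^{-1}(u\rho).$$
The resulting inequality is linear in the Besov norms, so Gronwall's lemma bounds them.
\end{proof}

For the CH equation in $H^s$, $s>\frac32$, the same continuation criterion is classical; see \cite[Lemma 2.1]{lyy}. Thus our $T^*$ is the time in (Q1).

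\section{The proofs of the abstract theorems}

\begin{proof}[\rm\textbf{The proof of Theorem \ref{abs1}:}]
\textbf{Step 1. The factorization.}
Both $\mathcal KG$ and $GK$ solve $Y_t=LY$ with $Y(0)=K$, so they are equal. Consequently
$$(G^*G)_t=\tfrac12G^*(\mathcal K+\mathcal K^*)G=\tfrac12\big(G^*G\,K+K^*\,G^*G\big).$$
The operator $E$ solves the same linear problem, hence $G^*G=E$. In particular $\|G(t)\|^2\le e^{|t|\|K\|}$. Since $L(t)$ leaves $L^2(\xi,\infty)$ invariant, $G(t)$ maps this subspace bijectively onto itself.

\textbf{Step 2. Proof of (1) and (2).}
For $\psi\in L^2(\xi,\infty)$ we have
$$\frac{\rm d}{{\rm d}t}\langle b,G\psi\rangle=-\langle L^*b,G\psi\rangle+\langle b,LG\psi\rangle=0.$$
Thus $\tilde f=G(t)^{-1}b(t)\in L^2(\xi,\infty)$ satisfies
$$\langle E(t)\tilde f,\psi\rangle=\langle b(t),G(t)\psi\rangle=\langle b(0),\psi\rangle.$$
This says that $\tilde f=f(t)$, and the choice $\psi=f(t)$ gives (1). Next,
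$$b(t)-f(t)=\int_0^tL(\tau)G(\tau)f(t)\ud\tau.$$
The function $G(\tau)f(t)$ vanishes to the left of $\xi$. Under the assumption of (2), the Cauchy-Schwarz inequality shows that the right-hand side is $O(\sqrt{x-\xi})$ as $x\downarrow\xi$.

\textbf{Step 3. Proof of (3).}
By \eqref{lax}, $({\rm Id}-\Pi)L=({\rm Id}-\Pi)L({\rm Id}-\Pi)$. Hence $({\rm Id}-\Pi)G(t)a(0)$ solves the equation of $a$ and equals $a(t)$. The bound on $\|G(t)\|$ completes the proof.
\end{proof}

\begin{proof}[\rm\textbf{The proof of Theorem \ref{abs2}:}]
Write $H(t)=K\coth(tK/2)-S$ and $f(t)=(\Pi e^{tK}\Pi)^{-1}g$.

\textbf{Step 1. The kernel of $H(t)$.}
The operator $\Phi=\Phi(t)$ is positive and invertible, and $K\Phi=e^{tK}-{\rm Id}$. The identity $\lambda\coth(t\lambda/2)=\lambda+2\lambda/(e^{t\lambda}-1)$ gives
$$\tfrac12H=\Phi^{-1}+\Pi K-\ell(\cdot)g.$$
Let $R={\rm Id}-\Pi+\Pi e^{tK}$. It is block triangular with the diagonal blocks ${\rm Id}$ and $\Pi e^{tK}\Pi$. So it is invertible, and $Rf=g$. We obtain
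\begin{equation}\label{key}
\tfrac12H\Phi=R-\ell(\Phi\,\cdot)g=R\big({\rm Id}-\ell(\Phi\,\cdot)f\big).
\end{equation}
The last factor is a perturbation of the identity of rank at most one. Therefore $H(t)$ is a Fredholm operator for every $t>0$. Its kernel has dimension one if $\Delta(t)=0$, and is trivial otherwise.

\textbf{Step 2. Counting the eigenvalues.}
The family $H(t)$ is self-adjoint and norm continuous, and $H(t)\ge2/t-\|S\|$. The bottom of its essential spectrum is continuous in $t$ and positive for small $t$. By Step 1 it never equals zero, so it is always positive.

Let $\lambda_1(t)\le\lambda_2(t)\le\cdots$ be the min-max values of $H(t)$. Those which are nonpositive are finite in number, and they list the nonpositive spectrum with multiplicity. For $0<\tau<t$, the function $\lambda\coth(\tau\lambda/2)-\lambda\coth(t\lambda/2)$ is continuous and positive on the compact set $\sigma(K)$. Hence $H(\tau)-H(t)\ge\delta$ for some $\delta>0$. Each $\lambda_j$ is thus continuous, strictly decreasing, and positive for small $t$. It follows that
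$$\#\{j:\lambda_j(t)<0\}=\sum_{0<\tau<t}\dim\ker H(\tau).$$
By Step 1 this is the number of zeros of $\Delta$ in $(0,t)$.
\end{proof}

\section{Applications}

\begin{proof}[\rm\textbf{The proof of Theorem \ref{formula}:}]
\textbf{Step 1. A closed system for two functions.}
Take the solution of Lemma \ref{local} and set
$$a=e^{y/2}\big(\tfrac12UZ-W\big),\qquad b=e^{-y/2}Z,\qquad A=\int_{-\infty}^\xi|a|^2,\qquad B=\int_\xi^\infty|b|^2.$$
Initially $a=\frac12e^{\xi/2}v_0$ and $b=e^{-\xi/2}$. By \eqref{con}, $B=e^{-y}$ and
$$2|a|^2+\big(\tfrac12e^yU^2\big)_\xi=e^y\big(U^2|Z|^2+2|W|^2\big).$$
Integration over $(-\infty,\xi)$ gives $2A=e^y(P-Q-\frac12U^2)$. On the other hand, \eqref{lag} yields
$$a_t=\tfrac12e^{y/2}\big(P-Q-\tfrac12U^2\big)Z,\qquad b_t=-e^{-y}a.$$
We arrive at
\begin{equation}\label{ab}
a_t=Ab,\qquad b_t=-Ba.
\end{equation}
The normalized functions $w=e^{-\xi/2}a$ and $z=e^{\xi/2}b$ belong to $C^1(I;L^2_{\rm ul})$ and satisfy
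\begin{equation}\label{wz}
w_t=e^{-\xi}A\,z,\qquad z_t=-e^{\xi-y}w,\qquad (w,z)|_{t=0}=\big(\tfrac12v_0,1\big).
\end{equation}

\textbf{Step 2. The Lax equation.}
Define
$$L\psi(x)=b(x)\int_{-\infty}^x\overline a\,\psi,\qquad L^*\psi(x)=a(x)\int_x^\infty\overline b\,\psi,\qquad \mathcal K=L+L^*.$$
By Lemma \ref{volterra} these operators are bounded and $C^1$ in $t$, and $\mathcal K(0)$ is the operator \eqref{K}. For $s<x$, the kernels of $LL^*$ and $L^*L$ are $b(x)\overline{b(s)}A(s)$ and $a(x)\overline{a(s)}B(x)$. By \eqref{ab} their difference is $\partial_t\big(b(x)\overline{a(s)}\big)$. The region $s>x$ follows by taking adjoints. Hence
$$\mathcal K_t=LL^*-L^*L=L\mathcal K-\mathcal KL,$$
and \eqref{lax} holds for every $\xi$.

\textbf{Step 3. The formula.}
By \eqref{ab}, the functions $\Pi b$ and $({\rm Id}-\Pi)a$ solve the equations in Theorem \ref{abs1}. Since $\Pi b(0)=e^{-\xi/2}e_\xi$, part (1) of that theorem gives
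$$e^{\xi-y}=e^\xi B=\langle f_{t,\xi},e_\xi\rangle=\langle e^{tK}f_{t,\xi},f_{t,\xi}\rangle.$$
The time derivative of $\langle(\Pi e^{tK}\Pi)^{-1}e_\xi,e_\xi\rangle$ is $-\langle Ke^{tK}f_{t,\xi},f_{t,\xi}\rangle$. As $U=y_t$, this proves \eqref{sol} on $I$.

Suppose that $v_0$ is continuous near $\xi$. Then so are $a$, $b$ and every function in the range of $K$. In particular
\begin{equation}\label{trace}
f_{t,\xi}=e_\xi-\Pi(e^{tK}-{\rm Id})f_{t,\xi}
\end{equation}
has a limit at $\xi+$. By Theorem \ref{abs1}(2) this limit is $e^{\xi/2}b(t,\xi)=z(t,\xi)$. Together with \eqref{con}, this proves \eqref{z}.

\textbf{Step 4. The formula holds for all times.}
From \eqref{sol} and Theorem \ref{abs1}(3) we get
\begin{equation}\label{bounds}
|U|\le\|K\|,\qquad |y-\xi|\le|t|\|K\|,\qquad e^{-\xi}A(t,\xi)\le\frac{e^{|t|\|K\|}}4\int_{-\infty}^\xi e^{x-\xi}|v_0|^2\ud x.
\end{equation}
So the coefficients of \eqref{wz} are bounded on $(I\cap[-T,T])\times\R$ for every $T$. Gronwall's lemma, used in both directions of time, gives there
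\begin{equation}\label{size}
|w(t,\xi)|+|z(t,\xi)|\asymp1+|v_0(\xi)|.
\end{equation}
Hence $Z=e^{(y-\xi)/2}z$ and $W=\frac12UZ-e^{(\xi-y)/2}w$ are bounded in $L^2_{\rm ul}$. By \eqref{con} and \eqref{bounds} the solution is bounded in $X$, and Lemma \ref{local} gives $I=\R$.
\end{proof}

\begin{proof}[\rm\textbf{The proof of Theorem \ref{time}:}]
\textbf{Step 1. One particle.}
Let $\ell(\psi)=(K\psi)(\xi)$. By \eqref{K},
$$\ell(\psi)=\ell_-(\psi)+\tfrac12v_0(\xi)\langle\psi,e_\xi\rangle,\qquad \ell_-(\psi)=\frac12\int_{-\infty}^\xi e^{(s-\xi)/2}\,\overline{v_0}\,\psi\ud s,$$
and $\Pi K({\rm Id}-\Pi)\psi=\ell_-(\psi)e_\xi$. So $\ell$ is bounded, and \eqref{S} becomes
$$S_\xi=K-2\Pi K+2\ell(\cdot)e_\xi.$$
This operator is self-adjoint by \eqref{S}, because $v_0(\xi)$ is real. We apply Theorem \ref{abs2} with $g=e_\xi$. By \eqref{trace},
$$\Delta(t)=1-\big((e^{tK}-{\rm Id})f_{t,\xi}\big)(\xi)=z(t,\xi).$$
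By \eqref{z} the zeros of $\Delta$ are the breaking times of the particle $\xi$. This proves (1).

\textbf{Step 2. The lifespan.}
Let $v_0\in C_b$. By \eqref{wz}, \eqref{bounds} and \eqref{size}, both $z$ and $z_t$ are locally Lipschitz in $t$, uniformly in $\xi$. Lemma \ref{ident} therefore gives
$$T^*=\inf\Big\{t>0:\ \inf_\xi|z(t,\xi)|=0\Big\}.$$
In particular $T^*\le\inf_\xi T(\xi)$. For the converse, suppose $T^*<\infty$ and choose $\xi_n$ with $z(T^*,\xi_n)\to0$.

For the CH equation $z$ is real. By \eqref{size} and \eqref{wz}, $|z_t(T^*,\xi_n)|$ is bounded below for large $n$. Hence $z(\cdot,\xi_n)$ has a zero $t_n$ with $t_n\to T^*$, and $\inf_\xi T(\xi)\le T^*$.

In case (3), \eqref{con} shows that $\rho_0(\xi_n)\to0$. So the sequence $\xi_n$ is bounded, after translation by periods in the periodic case. A limit point $\xi$ satisfies $\rho_0(\xi)=0$ and $z(T^*,\xi)=0$, that is, $T(\xi)\le T^*$.

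The second equality in \eqref{T} holds because $K\coth(tK/2)$ decreases in $t$.
\end{proof}

\begin{proof}[\rm\textbf{The proof of Theorem \ref{holder}:}]
\textbf{Step 1. Proof of (1).}
By \eqref{bounds}, $e^{-\xi}A\to0$ as $|\xi|\to\infty$, uniformly on $[0,T^*]$. Then \eqref{wz} shows that $w\to0$ and $z\to1$ in the same sense. Moreover $z>0$ for $0\le t<T^*$, and $\inf z_*=0$. Thus $z_*\ge0$, and $\Gamma=\{z_*=0\}$ is compact and nonempty. On $\Gamma$ we have $z_t\le0$ at time $T^*$, so $w>0$ there by \eqref{wz} and \eqref{size}.

At time $T^*$, the identities \eqref{con} read
$$y_\xi=e^{y-\xi}z_*^2,\qquad U_\xi=Uy_\xi-2wz_*.$$
Hence $y_\xi\asymp z_*^2$ and $|U_\xi|\le Cz_*$ on $\R$, while $-U_\xi\asymp z_*$ on the $\delta$-neighbourhood $\Gamma_\delta$ of $\Gamma$ for some $\delta\in(0,1)$. The first two relations show that \eqref{rh} implies $u(T^*)\in C^{0,\alpha}_{\rm loc}$. Conversely, this regularity implies \eqref{rh} for $J\subset\Gamma_\delta$. Any other $J$ with $|J|\le1$ contains an interval of length $\delta|J|/2$ outside $\Gamma_{\delta/2}$, where $z_*$ is bounded below. For such $J$ both integrals in \eqref{rh} are comparable to $|J|$, so \eqref{rh} holds as well.

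By the Cauchy-Schwarz inequality, \eqref{rh} is always true for $\alpha=\frac12$.

\textbf{Step 2. The role of the momentum.}
If $u_0\in C^{N+1}$, then $a$ and $b$ are $C^N$ in $\xi$. This follows by induction from \eqref{ab}, since $A$ and $B$ have one more derivative than $a$ and $b$. Let $N\ge1$. Using $A_\xi=a^2$ and $B_\xi=-b^2$, we find
$$(a_\xi b-ab_\xi)_t=(a^2b+Ab_\xi)b-Baa_\xi-Abb_\xi-a(b^2a-Ba_\xi)=0.$$
The initial value of $a_\xi b-ab_\xi$ is $\frac12m_0$. So at time $T^*$, for $\xi$ near a point $\xi_0\in\Gamma$,
\begin{equation}\label{ba}
z_*(\xi)\asymp\frac{b(\xi)}{a(\xi)}=-\int_{\xi_0}^\xi\frac{m_0}{2a^2}\ud\eta.
\end{equation}
The left-hand side is nonnegative. Therefore $m_0(\xi_0)=0$, and for smooth data the order of this zero is odd or infinite.

Under the assumption of (3), $m_0$ has a fixed sign on each side of $\xi_0$. Then \eqref{ba} gives $z_*\asymp|\xi-\xi_0|^{k+1}$ with $k=k(\xi_0)$. In particular $\Gamma$ is finite. Let $J$ be close to $\xi_0$ and put $d=\sup_J|\xi-\xi_0|$, so that $|J|\le2d$. We have
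$$\Big(\int_Jz_*\Big)\Big(\int_Jz_*^2\Big)^{-\alpha}\asymp|J|^{1-\alpha}d^{(k+1)(1-2\alpha)}\le Cd^{\,k+2-\alpha(2k+3)},$$
and the last bound is attained, up to a constant, by $J=[\xi_0,\xi_0+d]$. So \eqref{rh} holds near $\xi_0$ exactly when $\alpha\le\frac{k+2}{2k+3}$. This fraction decreases in $k$, and (3) follows.

\textbf{Step 3. The upper bounds.}
Suppose that $z_*\in C^N$, and that $z_*$ and its derivatives of order less than $N$ vanish at $\xi_0$. We claim that
\begin{equation}\label{upper}
\alpha(u_0)\le\frac{N+1}{2N+1}.
\end{equation}
Let $[\xi_0,\xi_1]$ be the largest interval starting at $\xi_0$, possibly a point, on which $z_*=0$. The same derivatives vanish at $\xi_1$. For $J=[\xi_1,\xi_1+\epsilon]$ the number $\mu=\int_Jz_*$ is positive and tends to $0$ with $\epsilon$. Extend $z_*|_J$ by zero to the left, and apply the Gagliardo-Nirenberg inequality
$$\|g\|_{L^\infty}\le C_N\|g\|_{L^1}^{\frac N{N+1}}\|g^{(N)}\|_{L^\infty}^{\frac1{N+1}}$$
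on the half-line $(-\infty,\xi_1+\epsilon]$. It gives $\int_Jz_*^2\le C\mu^{\frac{2N+1}{N+1}}$. Letting $\epsilon\to0$ in \eqref{rh} proves \eqref{upper}.

If $u_0\in C^2$ we may take $N=1$. If $u_0\in C^3$ we may take $N=2$, because $z_*$ has a minimum at $\xi_0\in\Gamma$. This proves (2). If $u_0\in C^\infty$ and $k(\xi_0)=\infty$, then by \eqref{ba} every $N$ is allowed, so $\alpha(u_0)=\frac12$. If all the orders are finite, (3) applies.\end{proof}

\begin{proof}[\rm\textbf{The proof of Theorem \ref{nov}:}]
\textbf{Step 1. The Lagrangian system.}
For $0\le t<T^*$ let $y$ be the flow of $u^2$, and put $v=u-u_x$, $U=u\circ y$, $V=v\circ y$. The right-hand side of \eqref{N} is $C^1$ in $x$, so $V$ is $C^1$ in $t$. We have $(1-\partial_x){\rm p}\ast g=\int_{-\infty}^xe^{s-x}g(s)\ud s$ and
$$u^3+\tfrac32uu_x^2-\tfrac12u_x^3=\tfrac12v^3+\tfrac12(1+\partial_x)u^3.$$
Applying $1-\partial_x$ to \eqref{N} therefore gives
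$$V_t=\tfrac12UV^2-U^2V+\tfrac12e^{-y}\int_{-\infty}^ye^xv^3\ud x,\qquad \big(\sqrt{y_\xi}\big)_t=U(U-V)\sqrt{y_\xi}.$$
This time we set $a=e^yV^2\sqrt{y_\xi}$, $b=e^{-y}\sqrt{y_\xi}$, $c=V\sqrt{y_\xi}$, and
$$A=\int_{-\infty}^\xi ac=\int_{-\infty}^ye^xv^3\ud x,\qquad B=\int_\xi^\infty bc=e^{-y}U.$$
The two equations above, together with $y_t=U^2$, yield
\begin{equation}\label{abc}
a_t=Ac,\qquad b_t=-Bc,\qquad c_t=\tfrac12(Ab-Ba),
\end{equation}
with $(a,b,c)=(e^\xi v_0^2,e^{-\xi},v_0)$ at $t=0$. The functions $e^{-\xi}a$, $e^\xi b$ and $c$ are $C^1$ in $t$ with values in $L^\infty$.

\textbf{Step 2. The Lax equation.}
Let $N$ be the operator with kernel $b(x)a(s)$ for $s<x$ and $-a(x)b(s)$ for $s>x$. This kernel is $O(e^{-|x-s|})$. So $N$ is bounded on $L^\infty$ and on $L^2$, is $C^1$ in $t$, and is skew-adjoint on $L^2$. The last equation in \eqref{abc} is $c_t=\frac12Nc$. Since $v_0\in L^2\cap L^\infty$, uniqueness for this linear equation gives $c\in C^1([0,T^*);L^2)$ and $\|c\|=\|v_0\|$.

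Let $L\psi(x)=c(x)\int_{-\infty}^xc\,\psi$ and $\mathcal K=2L-N$. Then $\mathcal K(0)=M$ and $L+L^*=\frac12(\mathcal K+\mathcal K^*)$. Let the indices $1$ and $2$ denote evaluation at the first and the second argument $x_1,x_2$ of a kernel. We compute
\begin{align*}
x_2>x_1:&\quad LN=-c_1A_1b_2,&&NL=-a_1B_2c_2;\\
x_2<x_1:&\quad LN=c_1\big((B_2-B_1)a_2-A_2b_2\big),&&NL=c_2\big((A_1-A_2)b_1-a_1B_1\big).
\end{align*}
In both regions \eqref{abc} gives $LN-NL=N_t-2L_t$. This is the equation $\mathcal K_t=L\mathcal K-\mathcal KL$, so \eqref{lax} holds.

\textbf{Step 3. The formula.}
By \eqref{abc}, $\Pi b$ and $({\rm Id}-\Pi)a$ solve the equations in Theorem \ref{abs1}. Here $\Pi b(0)=e^{-\xi}e_\xi^2$ and $\|\Pi b\|^2=\frac12e^{-2y}$, which proves the first identity in \eqref{solN}. Furthermore,
$$(G^*c)_t=G^*\big(L^*+\tfrac12N\big)c=\tfrac12G^*\mathcal K^*c=\tfrac12M^*G^*c,$$
so $G^*c=e^{tM^*/2}v_0$. It follows that
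$$e^{-y}U=\langle\Pi b,c\rangle=e^{-\xi}\langle Gf_{t,\xi},c\rangle=e^{-\xi}\langle e^{tM/2}f_{t,\xi},v_0\rangle,$$
which is the second identity.

\textbf{Step 4. The lifespan.}
The operators $M$ and $M^*$ map $L^2$ boundedly into $C_b$. With $E(t)=e^{tM^*/2}e^{tM/2}$, the function
$$z(t,\xi)=f_{t,\xi}(\xi+)=1-\big((E(t)-{\rm Id})f_{t,\xi}\big)(\xi)$$
is therefore defined for all $t$, and is continuous in $t$ uniformly in $\xi$. For $0\le t<T^*$, Theorem \ref{abs1}(2) gives $z=e^\xi b=e^{\xi-y}\sqrt{y_\xi}$, so $\inf_\xi z(t,\xi)>0$.

Suppose that $T^*<\infty$ and $\inf_\xi z(T^*,\xi)\ne0$. Then $z$ is bounded below by a positive constant on $[0,T^*]\times\R$. By Theorem \ref{abs1} and the conservation of $\|c\|$, the functions $y-\xi$, $e^{-\xi}A$ and $e^\xi B$ are bounded on $[0,T^*)\times\R$. Then \eqref{abc} is a linear system with bounded coefficients for $(e^{-\xi}a,e^\xi b,c)$, so $c$ is bounded. Hence $V=e^{\xi-y}c/z$ is bounded, and so are $u=\int_x^\infty e^{x-s}v(s)\ud s$ and $u_x=u-v$. By Lemma \ref{besov} the solution extends beyond $T^*$, a contradiction. This proves the formula for $T^*$.
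\end{proof}

\end{document}
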